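# Arithmeticity of Jones representations of braid groups at algebraic parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q\neq0$ be an algebraic number that is not a root of unity. We prove that the commutator subgroup of the braid group $B_n$ has $S$-arithmetic image in the Burau representation at $q$ once $n$ is large. The same holds for every Jones representation whose Young diagram has at least $(1-\varepsilon)n$ boxes in its first row, where $\varepsilon>0$ depends only on $q$. For real $q$, the Burau and non-hook images in this range are lattices in $SL_d(\mathbb R)$ if $q+q^{-1}\in\mathbb Z$, and are dense otherwise. Roots of unity aside, we also determine all complex parameters at which the Burau representation is discrete for every $n$.

## 1. Introduction

Let $\Lambda=\mathbb Z[t^{\pm1}]$, with the involution $\bar t=t^{-1}$. The Hecke algebra is the quotient of $\Lambda[B_n]$ by the relations $(\sigma_i-1)(\sigma_i+t)=0$. For a partition $\lambda$ of $n$, let $S^\lambda$ be the Specht module, normalized so that $\sigma_i$ acts as $1$ on $S^{(n)}$. Setting $t=q\in\mathbb C^\times$ gives the Jones representation [J]
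$$\rho_{\lambda,q}:B_n\to GL_d(\mathbb C),\qquad d=d_\lambda .$$
The partition $(n-1,1)$ gives the reduced Burau representation. We study
$$\Gamma_{\lambda,q}=\rho_{\lambda,q}(B_n'),\qquad B_n'=[B_n,B_n].$$
This group and the scalars coming from the centre of $B_n$ generate a subgroup of finite index in the full image.

Suppose that $q$ is algebraic and not a root of unity. Put
$$x=q+q^{-1},\qquad F=\mathbb Q(x),\qquad E=F[t]/(t^2-xt+1).$$
Let $S$ consist of the archimedean places of $F$ and the finite places where $|x|>1$, and let $\mathcal O$ be the ring of $S$-integers. The module $W_\lambda=S^\lambda\otimes_\Lambda E$ carries an invariant Hermitian form. Let $G_\lambda=SU(W_\lambda)$, an algebraic group over $F$. The substitution $t\mapsto q$ identifies $G_\lambda(\mathbb C)$ with $SL_d(\mathbb C)$, and
$$\Gamma_{\lambda,q}\subset G_\lambda(\mathcal O).$$
The basic question is whether this inclusion has finite index (the image is *arithmetic*) or infinite index (the image is *thin*).

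### Previous results

Building on Squier [Sq], Scherich [S1] used the invariant form to show that each Jones representation is discrete at infinitely many Salem numbers, with image *contained in* a lattice of $SL_d(\mathbb R)$. She classified the discrete real Burau specializations for $n=3$ in [S2].

Arithmeticity theorems have been available at roots of unity. A'Campo [A] treated the Burau representation at $q=-1$. Venkataramana [V1] proved that the Burau image at a primitive $e$-th root of unity is arithmetic when $n\ge 2e+1$. See [V2, MN] for the Gassner analogue, and [DM, Mc] for thin examples with few strands.

For other parameters and other diagrams, the known results concern closures of the image. These include topological and Zariski density [FLW, K], images over finite fields [BMM], and $(t-1)$-adic density [Sa]. I know of no earlier arithmeticity theorem in unbounded rank for a parameter that is not a root of unity, or for Jones representations other than the hooks.

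### New results

Call $\lambda$ *admissible* if $\lambda=(n-1,1)$ or $\lambda$ is not a hook. The other hooks give exterior powers of the Burau representation, so nothing is lost by omitting them.

**Theorem A.** *Let $q\ne0$ be an algebraic number that is not a root of unity. There is an effectively computable integer $L=L(q)\ge4$ with the following property. Let $\lambda$ be an admissible partition of $n$, put $m=n-\lambda_1$, and suppose that*
$$n\ge (m+3)L .$$
*Then $G_\lambda$ has $F$-rank at least $2$, and $\Gamma_{\lambda,q}$ has finite index in $G_\lambda(\mathcal O)$. Moreover, for fixed $n$, the image of $B_n'$ has finite index in $\prod_\lambda G_\lambda(\mathcal O)$, the product being over all such $\lambda$.*

For example, if $q=a/b\neq0,\pm1$ is rational and in lowest terms, then $\Gamma_{\lambda,q}$ is commensurable with $SL_d(\mathbb Z[1/ab])$. Since $m$ may be proportional to $n$, the theorem includes representations whose dimension is exponential in $n$. Transposing $\lambda$ dualizes the representation of $B_n'$, so diagrams with a long first column are covered too.

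**Corollary B.** *In Theorem A, suppose that $q$ is real.*

1. *If $q+q^{-1}\in\mathbb Z$, then $\Gamma_{\lambda,q}$ is a non-uniform lattice in $SL_d(\mathbb R)$. For $q=(3+\sqrt5)/2$ this holds whenever $n\ge4m+12$.*
2. *Otherwise $\Gamma_{\lambda,q}$ is dense in $SL_d(\mathbb R)$.*

So in this range the discrete images at quadratic Salem numbers are themselves lattices, while every other Salem number gives a dense image.

**Theorem C.** *Let $q\in\mathbb C^\times$ be algebraic or transcendental, but not a root of unity. The Burau image $\Gamma_{(n-1,1),q}$ is discrete for all $n$ if and only if $q+q^{-1}$ is a rational integer or an imaginary quadratic integer.*

These results do not cover diagrams with neither a long row nor a long column. They also do not decide thinness in the cocompact lattices of [S1], where the Salem number is chosen after $n$.

### Method

As in [V1], we prove arithmeticity by producing unipotent elements. At a root of unity these come from the degeneration of the Hermitian form. At our parameters the form never degenerates, so another source is needed.

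In §3 we construct a braid whose Burau matrix at $q$ has top left entry exactly $1$ but moves the first basis vector. In §5 we show that this one braid displaces a large subspace of each representation in a totally isotropic direction. Its commutators with braids in the kernels of smaller representations are then unipotent. Superrigidity and induction show that those kernels are large. A criterion proved in §4 converts these unipotent elements into arithmeticity.

## 2. Preliminaries

Until §6, $q$ is algebraic and not a root of unity. Let $R$ be the image of $\Lambda$ in $E$. The ring $\mathcal O$ is the normalization of $\mathbb Z[x]$, so $\mathbb Z[x]$ contains a nonzero ideal of $\mathcal O$. Integral points of $G_\lambda$ are taken with respect to the $\mathcal O$-lattice spanned by $S^\lambda\otimes R$.

The algebra $E$ is either a quadratic field extension of $F$ or $F\times F$. Over each field factor of $E$ the Hecke algebras are split semisimple, and the Specht modules are the simple modules. The branching rule and Young's rule hold as for symmetric groups [Mat].

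Sesquilinearity of the generic representations [S1] gives $\chi_\lambda(b^{-1})=\overline{\chi_\lambda(b)}$ for their characters. Hence $W_\lambda$ is isomorphic to its conjugate dual. By Schur's lemma and Hilbert's Theorem 90, it has a nondegenerate invariant Hermitian form $\langle\, ,\rangle$, which we take to be linear in the first variable. For the same reason, distinct isotypic components for a standard braid subgroup are orthogonal.

A vector $z$ is *primitive* if $Ez\cong E$. We use two standard facts, which also hold when $E=F\times F$.

- A primitive isotropic vector in a nondegenerate space lies in a hyperbolic plane $\mathbb H$.
- In $\mathbb H\perp\mathbb H$, the orthogonal complement of a vector of nonzero norm contains a hyperbolic plane. This follows from Witt's theorem.

We rely on three published theorems. In the first two, $H$ is a simply connected, absolutely almost simple $F$-group of $F$-rank at least $2$.

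**(R)** (Raghunathan [R1].) Let $U^\pm$ be the unipotent radicals of opposite minimal parabolic $F$-subgroups. For every nonzero ideal $\mathfrak a\subset\mathcal O$, the congruence subgroups $U^+(\mathfrak a)$ and $U^-(\mathfrak a)$ generate a subgroup of finite index in $H(\mathcal O)$.

**(M)** (Margulis [Ma, Ch. VIII].) Let $\Delta$ have finite index in $H(\mathcal O)$. Every noncentral normal subgroup of $\Delta$ has finite index. Every homomorphism $\Delta\to PGL_D(\mathbb C)$ with $D\geq2$ and Zariski dense image is induced by an embedding $F\to\mathbb C$ and an algebraic epimorphism $H_{\mathbb C}\to PGL_D$.

**(BMM)** (Brunat–Magaard–Marin [BMM].) Let $\lambda$ be admissible and different from its transpose. Let $\alpha$ generate a finite field $\mathbb F$ over its prime field, and let its multiplicative order be sufficiently large in terms of $n$. Then the image of $B_n'$ on $S^\lambda$ at $t=\alpha$ is $SL_d(\mathbb F)$ or a full special unitary group in $SL_d(\mathbb F)$.

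**Lemma 2.1.** *Let $\lambda$ be admissible and different from its transpose. Then $B_n'$ has Zariski dense image in $G_\lambda$. If finitely many normal subgroups of $B_n'$ each have noncentral image, then their intersection has Zariski dense image.*

*Proof.* Since $q$ is not a root of unity, (BMM) applies to its reduction modulo almost every prime of $\mathbb Q(q)$. The resulting finite images have unbounded order, so $\Gamma_{\lambda,q}$ is infinite. In large characteristic these images act absolutely irreducibly on $\mathfrak{sl}_d$. By Burnside's theorem, so does $\Gamma_{\lambda,q}$. The Lie algebra of its Zariski closure is a nonzero submodule, hence is all of $\mathfrak{sl}_d$.

A normal subgroup with noncentral image is Zariski dense, because $SL_d$ is almost simple. The intersection of two such subgroups contains their commutator subgroup, which is again Zariski dense. ∎

## 3. A braid whose corner entry is 1

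Put $\pi=1-t$. In the unreduced Burau representation, $\sigma_i$ acts on coordinates $i,i+1$ of column vectors by
$$s=\begin{pmatrix}\pi&1\\ t&0\end{pmatrix}.$$
We also need
$$s^2=\begin{pmatrix}\pi^2+t&\pi\\ t\pi&t\end{pmatrix},\quad
s^{-1}=\begin{pmatrix}0&t^{-1}\\ 1&-t^{-1}\pi\end{pmatrix},\quad
s^{-2}=\begin{pmatrix}t^{-1}&-t^{-2}\pi\\ -t^{-1}\pi&t^{-1}+t^{-2}\pi^2\end{pmatrix}.$$

Let $c(g)\in\Lambda$ be the top left entry of the Burau matrix of a braid $g$. Let $\mathcal C$ be the set of all such entries, for braids on any number of strands. Write $g^+$ for $g$ with a trivial strand added on the left. Applying the factors in turn to the first basis vector gives
$$c(\sigma_1^{\,b}\,g^+\sigma_1^{\,a})=(s^b)_{11}(s^a)_{11}+(s^b)_{12}(s^a)_{21}\,c(g).$$
So $\mathcal C$ is stable under the following affine maps.

| $(a,b)$ | map |
|---|---|
| $(-1,-1)$ | $f_1(c)=t^{-1}c$ |
| $(1,1)$ | $f_2(c)=tc+\pi^2$ |
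| $(2,-1)$ | $f_3(c)=\pi c$ |
| $(1,-2)$ | $f_4(c)=t^{-1}\pi(1-c)$ |
| $(-2,-2)$ | $f_5(c)=t^{-2}+t^{-3}\pi^2c$ |

Let $P\subset\Lambda$ be the additive monoid generated by the elements $1+t+\dots+t^{j-1}$ and $t^{-1}+\dots+t^{-j}$, for $j\ge1$. Note that $P-P=\Lambda$.

**Lemma 3.1.** *We have $\mathcal C+\pi^2P\subset\mathcal C$. For any signs $\epsilon_0=1,\epsilon_1,\dots,\epsilon_k$, there is $c_0\in\Lambda$ such that*
$$c_0+\pi^2\left(P+\epsilon_1\pi P+\dots+\epsilon_k\pi^kP\right)\subset\mathcal C .$$

*Proof.* The maps $f_2^jf_1^j$ and $f_1^jf_2^j$ are the translations by $\pi^2$ times the generators of $P$. This proves the first claim.

The maps $f_3$ and $f_2f_4$ have linear parts $\pi$ and $-\pi$. Start from $1\in\mathcal C$ and apply $k$ of these maps, chosen so that the linear parts of the last $i$ have product $\epsilon_i\pi^i$ for every $i$. Inserting arbitrary translations from $\pi^2P$ before, between and after them gives the second claim. ∎

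**Proposition 3.2.** *There are $L\ge4$ and $g\in B_{L+1}$ whose Burau matrix over $R$ has first column $(1,-\pi,*,\dots,*)^{T}$.*

*Proof.* Let $\mathcal C_R$ be the image of $\mathcal C$ in $R$. Since $\pi$ is invertible in the finite-dimensional $\mathbb Q$-algebra $E$, there is a relation
$$a_0+a_1\pi+\dots+a_k\pi^k=0,\qquad a_i\in\mathbb Z,\quad a_0>0 .$$
Choose signs with $a_i=\epsilon_i|a_i|$, and let $Q$ be the image of $\sum_i\epsilon_i\pi^iP$ in $R$. This is an additive monoid containing the image of $P$. For $p\in P$,
$$-p=(a_0-1)p+\sum_{i\ge1}\epsilon_i\pi^i|a_i|\,p\in Q .$$
Hence $Q=R$, and Lemma 3.1 gives $c_0+\pi^2R\subset\mathcal C_R$. Applying $f_5$, we obtain
$$c_1+\pi^4R\subset\mathcal C_R\quad\text{for some } c_1\in t^{-2}+\pi^2R .$$

The ring $R/\pi^2R$ is finite, because it is additively generated by $1$ and $\pi$ and is killed by $a_0^2$. The image of $P$ in it is therefore a group, and so is the whole ring. Consequently
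$$\mathcal C_R\supset c_1+\pi^4R+\pi^2P=t^{-2}+\pi^2R .$$

As $t$ has finite order modulo $\pi^2R$, this coset contains $t^N$ for some $N\ge1$. Applying $f_1^{N-1}$ gives a braid $g_0$ with $c(g_0)=t$ in $R$. Then $g=\sigma_1^{-1}g_0^+\sigma_1^{-1}$ acts on the first basis vector by
$$(1,0,\dots)\mapsto(0,1,0,\dots)\mapsto(0,t,*,\dots)\mapsto(1,-\pi,*,\dots).$$
Add trivial strands on the right, if necessary, to make $L\ge4$. ∎

Every step of this construction is effective. This $L$ is the constant in Theorem A.

**Example 3.3.** If $q=(3+\sqrt5)/2$, then $\pi^2=t$ in $R$. The braid $g=\sigma_1^{-1}\sigma_2\sigma_3^{-1}\sigma_2\sigma_1^{-1}$ has first column $(1,-\pi,t\pi,t)^T$. So we may take $L=4$.

## 4. An arithmeticity criterion

In this section $W$ is any nondegenerate Hermitian space over $E$, and $G=SU(W)$ has Lie algebra $\mathfrak g$ over $F$. Let $\Gamma\subset G(\mathcal O)$ be a subgroup. The criterion below is in the spirit of Venkataramana's results on Zariski dense subgroups containing unipotent elements [V3].

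Call a nilpotent element $X\in\mathfrak g$ *good* if $\exp(aX)\in\Gamma$ for all $a$ in some nonzero ideal of $\mathcal O$. Scalar multiples and $\Gamma$-conjugates of good elements are good.

**Lemma 4.1.** *Let $\mathfrak n\subset\mathfrak g$ be a subalgebra of nilpotent endomorphisms, and let $N=\exp\mathfrak n$. Suppose that the image of $\Gamma\cap N$ in $\mathfrak n/[\mathfrak n,\mathfrak n]$ contains an $\mathcal O$-submodule that spans over $F$. Then $\Gamma$ contains a congruence subgroup $N(\mathfrak a)$, and every element of $\mathfrak n$ is good.*

*The hypothesis holds if $\mathfrak n$ is generated by good elements.*

*Proof.* Let $\mathfrak n_i$ be the lower central series, and put $N_i=\exp\mathfrak n_i$. Iterated commutators show that the image of $\Gamma\cap N_i$ in $\mathfrak n_i/\mathfrak n_{i+1}$ contains a spanning $\mathcal O$-submodule. The image of $N_i(\mathcal O)$ lies in a finitely generated $\mathcal O$-module. So the first image has finite index in the second, and $\Gamma\cap N$ has finite index in $N(\mathcal O)$.

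Thus $\Gamma$ contains all $M$-th powers of elements of $N(\mathcal O)$, for some $M\geq1$. Since $\exp$ and $\log$ are polynomial, every element of a sufficiently deep congruence subgroup is such a power. The remaining assertions are immediate. ∎

**Lemma 4.2.** *Let $H\subset G$ be a simply connected, absolutely almost simple $F$-subgroup of $F$-rank at least $2$. Suppose that the nilradicals $\mathfrak n^\pm$ of two opposite proper parabolic $F$-subalgebras of $\mathfrak h=\operatorname{Lie}H$ consist of good elements. Then $\Gamma\cap H$ has finite index in $H(\mathcal O)$.*

*Proof.* Write $\mathfrak h=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$, and take roots with respect to a maximal split torus in the common Levi subgroup. The subspace $\mathfrak n^-+[\mathfrak n^+,\mathfrak n^-]+\mathfrak n^+$ is a nonzero ideal, so it equals $\mathfrak h$.

Hence each root space $\mathfrak h_\alpha\subset\mathfrak l$ is spanned by brackets $[\mathfrak h_\beta,\mathfrak h_\gamma]$ with $\mathfrak h_\beta\subset\mathfrak n^+$, $\mathfrak h_\gamma\subset\mathfrak n^-$ and $\beta+\gamma=\alpha$. The roots $\beta$ and $\gamma$ are not proportional, since no nonzero multiple of $\beta$ is a root of $\mathfrak l$. So they are both positive for some ordering, and Lemma 4.1 shows that these brackets are good.

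By Lemma 4.1 again, every root space consists of good elements, and $\Gamma$ contains congruence subgroups of the unipotent radicals of two opposite minimal parabolic subgroups. Now apply (R). ∎

We use the infinitesimal form of Eichler's transformations. Let $\delta=t-t^{-1}\in E^\times$. For an isotropic vector $z$ and $u\in z^\perp$, put
$$X(z,u)=\langle\,\cdot\,,u\rangle z-\langle\,\cdot\,,z\rangle u,\qquad T_z=\delta\langle\,\cdot\,,z\rangle z .$$
Then $X(z,Ez)=FT_z$, and
$$[X(z,u),X(z,u')]=\big(\langle u,u'\rangle-\langle u',u\rangle\big)\langle\,\cdot\,,z\rangle z .\tag{1}$$
If $z$ is primitive, $\mathfrak n_z=X(z,z^\perp)$ is the nilradical of the parabolic subalgebra stabilizing $Ez$. The parabolics for $z$ and $z'$ are opposite when $\langle z,z'\rangle\in E^\times$.

**Proposition 4.3.** *Let $\Gamma$ be Zariski dense in $G$. Suppose that there are a primitive isotropic vector $z$ and a subspace $U_0\cong\mathbb H\perp\mathbb H$ of $z^\perp$ such that $X(z,u)$ is good for all $u\in U_0$. Then $\Gamma$ has finite index in $G(\mathcal O)$.*

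*Proof.* We will choose elements of $\Gamma$ satisfying finitely many nonempty Zariski open conditions. Nonemptiness can be checked over $\mathbb C$, where $G=SL_d$ acts on $\mathbb C^d\oplus(\mathbb C^d)^*$.

*Step 1: an arithmetic subgroup in dimension four.* By (1), $T_z$ is good. The group $SL_d$ is transitive on primitive isotropic vectors. So we can choose $z'\in\Gamma z$ such that $\langle z,z'\rangle\in E^\times$ and the orthogonal projection of $z'$ to $U_0$ has nonzero norm. Then $U_0\cap z'^\perp$ contains a hyperbolic plane $U_1$. Put
$$V=(Ez+Ez')\perp U_1\cong\mathbb H\perp\mathbb H .$$

As $T_{z'}$ is good, $\Gamma$ contains $\exp(aT_{z'})$ for some $a\ne0$. This element fixes $U_1$ pointwise and sends $z$ to
$$z''=z+a\delta\langle z,z'\rangle z'\in V,\qquad\text{with }\langle z'',z\rangle\in E^\times .$$
So $X(z,U_1)$ and $X(z'',U_1)$ both consist of good elements. By (1), they generate the nilradicals of opposite parabolic subalgebras of $\mathfrak{su}(V)$. Lemmas 4.1 and 4.2 show that $\Gamma\cap SU(V)$ has finite index in $SU(V)(\mathcal O)$. In particular,
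$$T_y\text{ is good for every }\gamma\in\Gamma\text{ and every isotropic }y\in\gamma V.\tag{2}$$

*Step 2: all of $\mathfrak n_z$ is good.* By Lemma 4.1, the set of $u\in z^\perp$ with $X(z,u)$ good is an $F$-subspace. Let $Y$ be the largest $E$-submodule contained in it. Then $Y\supset Ez+U_0$. Fix $u_0\in U_0$ of nonzero norm.

Let $y\in z^\perp$ be isotropic, with $T_y$ good and $\langle u_0,y\rangle\in E^\times$. We claim that $y\in Y$. For some $a\neq0$ the element $\exp(aT_y)$ lies in $\Gamma$, and it fixes $z$. For every $b\in E$, it conjugates $X(z,bu_0)$ to
$$X(z,bu_0)+X\big(z,\,ab\,\delta\langle u_0,y\rangle y\big).$$
So $X(z,Ey)$ consists of good elements, which proves the claim.

Suppose that $Y\ne z^\perp$, and choose $w\in Y^\perp\setminus Ez$. Choose $\gamma\in\Gamma$ such that the orthogonal projection $p$ onto $\gamma V$ satisfies
$$\langle pz,pz\rangle\neq0,\qquad pz\text{ and }pu_0\text{ are linearly independent over }E,\qquad pw\notin E\,pz .$$
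These conditions define a nonempty Zariski open set. Indeed, over $\mathbb C$ the map $p$ ranges over all idempotents of rank four on $\mathbb C^d$, acting by the transpose on the dual. A generic such idempotent gives $pz$ nonzero norm and keeps any given independent pair of vectors or covectors independent.

The space $V'=\gamma V\cap z^\perp$ is then nondegenerate of rank three and contains a hyperbolic plane. Also $\langle u_0,V'\rangle=E$ and $\langle V',w\rangle\ne0$. Over $F$, the norm is a nondegenerate isotropic quadratic form in six variables on $V'$. Its zero set is an irreducible cone that spans $V'$ and has Zariski dense $F$-points, so these points do not lie in a finite union of proper $F$-subspaces.

Hence there is an isotropic $y\in V'$ with $\langle u_0,y\rangle\in E^\times$ and $\langle y,w\rangle\ne0$. By (2) and the claim, $y\in Y$. This contradicts $w\in Y^\perp$.

So $\mathfrak n_z$ consists of good elements, and so does its conjugate $\mathfrak n_{z'}$. Lemma 4.2 completes the proof. ∎

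## 5. Proof of Theorem A

For a partition $\mu$ of $m\ge1$ and an integer $r\ge2m$, write $\mu[r]=(r-m,\mu_1,\mu_2,\dots)$. Let $n\geq r$ and $W=W_{\mu[n]}$.

### 5.1. Isotropic displacement

Let $I$ be an interval of $r$ consecutive strands, and let $B_I\cong B_r$ be its braid group. By the branching rule,
$$W=U_I\perp U_I^\perp ,$$
where $U_I\cong W_{\mu[r]}$, and $U_I^\perp$ is a sum of modules $W_{\nu[r]}$ with $\nu\subsetneq\mu$. The orthogonal projection onto $U_I$ is given by the central idempotent $e_I$ for $\mu[r]$ in the Hecke algebra of $B_I$.

By Young's rule, $W$ embeds in the following permutation module $M$. Its basis consists of the words of length $n$ with $n-m$ zeros and $\mu_j$ copies of each letter $j\geq1$. The generator $\sigma_i$ acts on positions $i,i+1$ by
$$aa\mapsto aa,\qquad ab\mapsto\pi\,ab+t\,ba,\qquad ba\mapsto ab\qquad(a>b).$$
On words with a single nonzero letter, this rule is the unreduced Burau representation of §3.

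**Lemma 5.1.** *The idempotent $e_I$ kills every word that has a nonzero letter outside $I$, and $U_I$ lies in the span of the remaining words. If $I$ and $J$ are disjoint intervals of length $r$, then $U_I\perp U_J$.*

*Proof.* Each of the two sets of words spans a $B_I$-submodule. A word with a nonzero letter outside $I$ has more than $r-m$ zeros inside $I$. By Young's rule, every constituent of the $B_I$-module it generates has first row longer than $r-m$. So $e_I$ kills the word. This proves the first sentence, which implies $e_IU_J=0$. ∎

**Lemma 5.2.** *Let $n=r+L$, $I=\{1,\dots,r\}$ and $U=U_I$. Let the braid $g$ of Proposition 3.2 act on the strands $r,\dots,r+L$. Then $Z=(g-1)U$ is totally isotropic, is orthogonal to $U$, and contains a primitive vector.*

*Proof.* Every word occurring in an element of $U$ has the form $w\,a\,0^L$, where $w$ has length $r-1$. If $a=0$, then $g$ fixes this word. If $a\ne0$, then Proposition 3.2 gives
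$$(g-1)(w\,a\,0^L)=-\pi\,(w\,0\,a\,0^{L-1})+\big(\text{terms with this letter }a\text{ further right}\big).\tag{3}$$
By Lemma 5.1, $e_IZ=0$, which means that $Z\perp U$. Since $g$ is an isometry, for $u,u'\in U$ we get
$$\langle u,u'\rangle=\langle gu,gu'\rangle=\langle u,u'\rangle+\langle(g-1)u,(g-1)u'\rangle .$$
So $Z$ is totally isotropic.

It remains to show that $Z\ne0$ over each field factor of $E$. Work over one factor. Let $j$ be the rightmost position of a nonzero letter in any word occurring in any element of $U$. If $j<r$, applying $\sigma_j$ produces an element of $U$ involving a word with a nonzero letter in position $j+1$. Hence $j=r$, and (3) shows that $Z\neq0$. ∎

**Lemma 5.3.** *If $r\ge3m$ and $\nu\subsetneq\mu$, then $d_{\nu[r]}<d_{\mu[r]}$.*

*Proof.* It suffices to treat the case where $\nu$ has one box fewer than $\mu$. Put $a_j=r-m+1-j$, and let $\mu_j'$ be the column lengths of $\mu$. The hook formula gives
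$$d_{\mu[r]}=\binom rm d_\mu\prod_{j=1}^m\frac{a_j}{a_j+\mu'_j},\qquad
d_{\nu[r]}=\binom r{m-1} d_\nu\prod_{j=1}^m\frac{a_j+1}{a_j+1+\nu'_j}.$$
Since $d_\mu\ge d_\nu$ and $\mu_j'\le\nu_j'+1$,
$$\frac{d_{\mu[r]}}{d_{\nu[r]}}\ge\frac{r-m+1}{m}\prod_{j=1}^m\frac{a_j}{a_j+1}=\frac{r-2m+1}{m}>1 .\qquad∎$$

### 5.2. A single representation

We prove the first assertion of Theorem A by induction on $m$. Let $\lambda=\mu[n]$ be admissible, with $n\ge(m+3)L$, and let $\Gamma$ be the image of $B_n'$ in $G_\lambda$. Put $r=n-L$, so that
$$r\ge(m+2)L\ge4m+2L .$$
Take $U$, $g$ and $Z$ as in Lemma 5.2. Neither $\mu[n]$ nor $\mu[r]$ equals its transpose, so Lemma 2.1 applies to both.

**Step 1: $U$ contains $\mathbb H\perp\mathbb H$.** Choose two disjoint intervals of length $2m+L$ among the first $r$ strands. By Lemma 5.1 applied to $U$, they give two orthogonal nondegenerate copies of $W_{\mu[2m+L]}$ in $U$. By Lemma 5.2, each contains a primitive isotropic vector, and hence a hyperbolic plane. In particular $G_\lambda$ has $F$-rank at least $2$.

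**Step 2: a large subgroup acts only on $U$.** Let $K$ be the subgroup of $B_r'$ that acts trivially on all $W_{\nu[r]}$ with $\nu\subsetneq\mu$. It is normal in $B_r$ and acts trivially on $U^\perp$. We claim that its image in $SU(U)$ is Zariski dense.

If $m=1$, then $K=B_r'$ and the claim is Lemma 2.1. Let $m\ge2$. The hook representations factor through the Burau representation. So $K$ is the intersection of the kernels $K_\nu$ of $B_r'$ on those $W_{\nu[r]}$ for which $\nu\subsetneq\mu$ and $\nu[r]$ is admissible.

For such $\nu$ we have $r\ge(|\nu|+3)L$. By induction, $B_r'/K_\nu$ has finite index in $G_{\nu[r]}(\mathcal O)$, and $G_{\nu[r]}$ has $F$-rank at least $2$. If $K_\nu$ acted centrally on $U$, we would get a homomorphism
$$B_r'/K_\nu\to PGL_D(\mathbb C),\qquad D=d_{\mu[r]},$$
with Zariski dense image. By (M), this would force $d_{\nu[r]}=d_{\mu[r]}$, contrary to Lemma 5.3. So every $K_\nu$ acts noncentrally on $U$, and Lemma 2.1 proves the claim.

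**Step 3: the additive span of $K$.** Let $A\subset\operatorname{End}_E(U)$ be the additive group generated by the elements $h-1$ with $h\in K$. It is closed under multiplication and under conjugation by $B_r$. We claim that it contains an $\mathcal O$-submodule that spans $\operatorname{End}_E(U)$ over $F$.

Over $\mathbb C$, the module $U$ becomes the sum of the standard representation of $SL_D$ and its dual, where $D=d_{\mu[r]}\ge3$. These are inequivalent, so by Step 2 the image of $K$ spans $\operatorname{End}_E(U)$ over $F$. Thus $FA$ is a two-sided ideal. It is nonzero in each simple factor, so $FA=\operatorname{End}_E(U)$.

Let $\theta$ be conjugation by $\sigma_1$, and put $A_1=(\theta-1)A\subset A$. The eigenvalues of $\sigma_1$ are $1$ and $-t$, so
$$(\theta+\theta^{-1}+x)(\theta-1)=0 .$$
Hence $A_1$ is a $\mathbb Z[x]$-module. It has nonzero projection to each simple factor, since $\sigma_1$ is not scalar there. The additive group generated by $AA_1A$ is therefore a $\mathbb Z[x]$-submodule of $A$ that spans $\operatorname{End}_E(U)$. Multiplying it by a nonzero ideal of $\mathcal O$ contained in $\mathbb Z[x]$ proves the claim.

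**Step 4: unipotent commutators.** Extend each $\psi\in\operatorname{Hom}_E(U,Z)$ by zero on $U^\perp$. Its adjoint $\psi^*$ has image in $U$ and vanishes on $Z^\perp\supset U+Z$. Put $X_\psi=\psi-\psi^*$. Then
$$X_\psi X_\chi=-\psi\chi^*,$$
and every product of three such operators is zero. So the $X_\psi$ generate a Lie algebra $\mathfrak n\subset\mathfrak{su}(W)$ of nilpotent endomorphisms.

Let $\varphi=(g-1)|_U$, which maps $U$ onto $Z$. The isometries $\exp X_\varphi$ and $g$ agree on $U$. So $\exp(-X_\varphi)\,g$ fixes $U$ pointwise and preserves $U^\perp$. It therefore commutes with every $h\in K$. Since $h$ fixes $Z$ pointwise, we obtain
$$ghg^{-1}h^{-1}=\exp(X_\varphi)\,h\exp(-X_\varphi)\,h^{-1}=\exp(X_\varphi)\exp(-X_{\varphi h^{-1}}).$$
This element lies in $\Gamma\cap\exp\mathfrak n$. Its class in $\mathfrak n/[\mathfrak n,\mathfrak n]$ is that of $X_{\varphi(1-h^{-1})}$.

The image of $\Gamma\cap\exp\mathfrak n$ in $\mathfrak n/[\mathfrak n,\mathfrak n]$ thus contains the class of $X_{\varphi a}$ for every $a\in A$. As $\varphi$ is onto and $E$ is semisimple, $\varphi\circ\operatorname{End}_E(U)=\operatorname{Hom}_E(U,Z)$. By Step 3 and Lemma 4.1, every $X_\psi$ is good.

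Choose a primitive $z\in Z$. For $u\in U$ and $\psi=\langle\,\cdot\,,u\rangle z$, we have $X_\psi=X(z,u)$. By Step 1 and Lemma 2.1, all the hypotheses of Proposition 4.3 hold. So $\Gamma$ has finite index in $G_\lambda(\mathcal O)$, which completes the induction.

### 5.3. The product

Let $\lambda\ne\kappa$ be partitions of $n$ satisfying the hypotheses of Theorem A. We show that the kernel of $B_n'$ on $W_\lambda$ acts noncentrally on $W_\kappa$.

Suppose not. By (M), the restriction of $\rho_{\kappa,q}$ to $B_n'$ is projectively equivalent to that of $\rho_{\lambda,q'}$, where $q'$ is a Galois conjugate of $q$ or $q^{-1}$. Since $B_n'$ is perfect for $n\ge5$, these restrictions are linearly equivalent. They are irreducible, so $\rho_{\kappa,q}\cong\chi\otimes\rho_{\lambda,q'}$ for a character $\chi$ of $B_n$. Comparing the eigenvalues of $\sigma_1$ leaves two cases:

- $\chi(\sigma_1)=1$ and $q'=q$. Then $\kappa=\lambda$.
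- $\chi(\sigma_1)=-q$ and $q'=q^{-1}$. Then $\kappa$ is the transpose of $\lambda$.

The first case is excluded by assumption. The second is impossible because both diagrams have first row longer than first column.

By Lemma 2.1, the intersection of the kernels on all $W_\lambda$ with $\lambda\ne\kappa$ has Zariski dense image in $G_\kappa$. By (M), this image has finite index in $G_\kappa(\mathcal O)$. Since this holds for every $\kappa$, Theorem A follows. ∎

## 6. Discreteness

Let $q$ be algebraic and not a root of unity, and let $v$ be the place given by the inclusion $F\subset\mathbb C$. Then $G_\lambda(F_v)$ is a closed connected subgroup of $SL_d(\mathbb C)$. It equals $SL_d(\mathbb R)$ when $q$ is real. We have $S=\{v\}$ exactly when $x$ is a rational integer or an imaginary quadratic integer.

If $S=\{v\}$, then $G_\lambda(\mathcal O)$ is a lattice in $G_\lambda(F_v)$ by the Borel–Harish-Chandra theorem. So $\Gamma_{\lambda,q}$ is discrete for every $\lambda$. In the range of Theorem A it is itself a lattice, and it is non-uniform because $G_\lambda$ is $F$-isotropic.

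If $S\ne\{v\}$ and $\lambda$ is in the range of Theorem A, then $G_\lambda$ is noncompact at the other places of $S$. By strong approximation [PR, Theorem 7.12], $G_\lambda(\mathcal O)$ is dense in $G_\lambda(F_v)$. By connectedness, so is its finite-index subgroup $\Gamma_{\lambda,q}$.

Together with Example 3.3, this proves Corollary B, and Theorem C for algebraic $q$.

**Proof of Theorem C for transcendental $q$.** We must show that the Burau image is not discrete for some $n$.

Embed $\Lambda$ in $\mathbb C^2$ by $t\mapsto(q,q^{-1})$, and let $\mathbb A$ be its real span. The ring $\mathbb Z[x]$ has infinite rank, so the identity component of its closure in $\mathbb C$ is a nonzero real subspace stable under $x$. Hence $\mathbb Z[x]$ is dense in $\mathbb R[x]$, which is $\mathbb R$ or $\mathbb C$. It follows that $\Lambda=\mathbb Z[x]+\mathbb Z[x]t$ is dense in $\mathbb A$.

We claim that $\mathcal C$ is also dense in $\mathbb A$. Since $\pi$ is invertible in $\mathbb A$, there is a real relation $\sum a_i\pi^i=0$ with $a_0>0$. Write $a_i=\epsilon_i|a_i|$ and $Q=\sum\epsilon_i\pi^iP$. By Dirichlet's approximation theorem, there are integers $b_i\ge0$ with $b_0\ge1$ for which $\sum\epsilon_ib_i\pi^i$ is arbitrarily small. Multiplying by $p\in P$ and subtracting $p$ shows that $-p$ lies in the closure of $Q$. That closure is an additive monoid, so it contains $P-P=\Lambda$. Lemma 3.1 now proves the claim.

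Choose a braid $g$ for which $c=c(g)$ is nonzero and arbitrarily small in $\mathbb A$, and let it act on the strands $3,\dots,n$. Let $p_1,\dots,p_n$ be the unreduced Burau basis. The half twists $\alpha=\sigma_2$ and $\beta=(g\sigma_2^{-1})\sigma_1(g\sigma_2^{-1})^{-1}$ act as pseudo-reflections, with $(-t)$-eigenvectors
$$a=p_2-p_3,\qquad b=p_1-c\,p_3+(\text{terms in }p_4,\dots,p_n).$$
Directly, $\alpha b=b-ca$. The vectors $a$ and $b$ have the same norm for Squier's form, and it follows that $\beta a=a-t\bar c\,b$.

Now set $t=q$ and rescale $b$. On the plane spanned by $a$ and $b$ we get
$$\alpha=\begin{pmatrix}-q&-\eta\\0&1\end{pmatrix},\qquad
\beta=\begin{pmatrix}1&0\\-\eta&-q\end{pmatrix},\qquad \eta^2=q\,c(q)\,c(q^{-1})\neq0 .$$
For small $\eta$, both elements fix pointwise a common complement of this plane. Their commutator is
$$\gamma=\alpha\beta\alpha^{-1}\beta^{-1}=1-\eta\,(1+q^{-1})\begin{pmatrix}0&1\\-1&0\end{pmatrix}+O(\eta^2).$$

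So $\gamma$ and $\alpha\gamma\alpha^{-1}$ are images of elements of $B_n'$ that lie arbitrarily close to the identity in $SL_2(\mathbb C)$. Since $q^2\ne1$, their first-order terms do not commute, so they do not commute for small $\eta$. By the Zassenhaus lemma [R2, Theorem 8.16], there is a fixed neighbourhood of the identity in $SL_2(\mathbb C)$ in which any two elements of a discrete subgroup commute. Hence $\Gamma_{(n-1,1),q}$ is not discrete. ∎
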